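\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Av}{\mathbb A}
\newcommand{\cR}{\mathcal R}

\title[Finite time blow-up in fKdV]{Finite time blow-up of negative energy solutions\\ in the fractional KdV equation\\ with weak dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the fractional Korteweg-de Vries equation
$$
\partial_t u-\partial_xD^{\alpha}u+\tfrac12\partial_x(u^2)=0,\qquad x\in\R,\quad 0<\alpha\le \tfrac29 .
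$$
We prove that every $H^2$ solution with negative energy, whose initial value has a mild decay on the right, blows up in {\it finite time}. No symmetry, size restriction, or closeness to a special profile is assumed. In this range of $\alpha$, the result establishes the formation of singularities conjectured by Klein and Saut, and gives an analogue of Glassey's criterion for an equation of KdV type. We also show that the data leading to blow-up are dense in the energy space.

The proof rests on a {\it new} monotonicity formula that couples the three local conservation laws of the equation. Its coercivity comes from an exact representation of the nonlocal mass flux in terms of Haar functions. After the algebraic tail of the solution is removed, the formula yields a Riccati inequality for the ratio of the exponentially weighted energy and mass.
\end{abstract}

\maketitle
\tableofcontents

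\section{Introduction}

We consider real-valued solutions of the fractional KdV (fKdV) equation
\begin{equation}\label{fKdV}
\partial_t u-\partial_xD^{\alpha}u+\frac12\partial_x(u^2)=0,\qquad x\in\R,\ t\in\R,
\end{equation}
where $D^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. This is the one-dimensional quadratic member of the family studied by Ria\~no and Roudenko in \cite{RR}. It reduces to the KdV equation for $\alpha=2$, to the Benjamin-Ono equation for $\alpha=1$, and to the inviscid Burgers equation in a moving frame for $\alpha=0$. For this reason \eqref{fKdV} is the standard model for asking how much dispersion is needed to prevent the singularities of Burgers' equation, see \cite{LPS14,KS15}.

Regular solutions conserve the mass and the energy
\begin{equation}
M[u]=\frac12\int u^2\,dx,\qquad E[u]=\frac12\int|D^{\frac\alpha2}u|^2\,dx-\frac16\int u^3\,dx,
\end{equation}
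and, when it is defined, the integral $\int u\,dx$. The scaling
\begin{equation}\label{scaling}
u_\lambda(x,t)=\lambda^\alpha u(\lambda x,\lambda^{1+\alpha}t)
\end{equation}
maps solutions to solutions and preserves the $\dot H^{s_c}$ norm, where $s_c=\frac12-\alpha$. Thus \eqref{fKdV} is $L^2$-supercritical for $\alpha<\frac12$ and energy-supercritical for $\alpha<\frac13$.

By the classical energy method (see \cite{ABFS,LPS14} or \cite[Section 3]{RR}), each $u_0\in H^2(\R)$ generates a unique maximal solution $u\in C([0,T^*);H^2(\R))$, and
\begin{equation}\label{alternative}
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\|\partial_xu(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
Concerning the finiteness of $T^*$, we recall the following.

\smallskip
\underline{Case:} $-1<\alpha<0$
\begin{itemize}
\item The dispersive term has lower order than the nonlinear one, and singularities of Burgers type persist. See Castro, C\'ordoba and Gancedo \cite{CCG}, Hur and Tao \cite{HT}, Hur \cite{Hur}, and Oh and Pasqualotto \cite{OP}.
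\end{itemize}

\underline{Case:} $\frac12<\alpha<2$
\begin{itemize}
\item All solutions are expected to be global. For results in this direction see Herr, Ionescu, Kenig and Koch \cite{HIKK} for $1<\alpha<2$, and Molinet, Pilod and Vento \cite{MPV} for $\frac67<\alpha<1$. The ground state solitary waves are unique \cite{FL}, and are orbitally stable as long as the solutions exist \cite{LPS15,RR}.
\end{itemize}

\underline{Case:} $0<\alpha\le\frac12$
\begin{itemize}
\item The question of blow-up was raised by Linares, Pilod and Saut \cite{LPS14}. On the basis of numerical simulations, Klein and Saut \cite{KS15} conjectured that suitable large localized data blow up in finite time.
\end{itemize}

\smallskip
There are two obstacles in the last case. First, as soon as $\alpha>0$, the dispersion dominates the nonlinearity at the small scales of a forming shock, so it cannot be treated as a perturbation. Second, Glassey's convexity argument \cite{Glassey} for the nonlinear Schr\"odinger equation has no direct counterpart for equations of KdV type (see the discussion in \cite{FHRY}). The blow-up theory for such equations has been developed near a ground state, at or close to the $L^2$-critical power. We refer to Merle \cite{Merle}, Martel and Merle \cite{MM}, Kenig, Martel and Robbiano \cite{KMR}, Martel and Pilod \cite{MP}, Koch \cite{Koch}, Lan \cite{Lan}, and Farah, Holmer, Roudenko and Yang \cite{FHRY}. In supercritical fractional models, the instability theorem of \cite{RR} gives solutions that leave a neighborhood of the solitary wave, without determining their fate. For \eqref{fKdV} with $\alpha\le\frac13$ there is no solitary wave to start from \cite{LPS14}.

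In this work we obtain a blow-up criterion for {\it large} data which, like Glassey's, involves only the sign of the energy and a decay condition.

\begin{theorem}\label{main}
Let $0<\alpha\le\frac29$. Assume that $u_0\in H^2(\R)$ satisfies $E[u_0]<0$ and
\begin{equation}\label{decay}
\liminf_{R\to+\infty}\,R\,\|u_0\|_{H^2(R,\infty)}=0 .
\end{equation}
Then the solution of \eqref{fKdV} with initial value $u_0$ blows up in finite time: $T^*<\infty$ and $\int_0^{T^*}\|\partial_xu(t)\|_{L^\infty}dt=\infty$.
\end{theorem}

The condition \eqref{decay} is of finite variance type. It holds if $\int_0^\infty x^2|\partial_x^ju_0|^2dx<\infty$ for $j=0,1,2$. Since \eqref{fKdV} is invariant under $(x,t)\mapsto(-x,-t)$, every Schwartz function with negative energy leads to blow-up in both time directions. For example, if $\varphi\in\mathcal S(\R)$ and $\int\varphi^3>0$, this applies to $u_0=A\varphi$ for all $A>3\|D^{\frac\alpha2}\varphi\|_{L^2}^2/\int\varphi^3$. In the range of Theorem \ref{main} we are not aware of any earlier example of a smooth solution that blows up.

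The proof also shows that a negative energy bump forces blow-up regardless of what lies far behind it.

\begin{corollary}\label{dense}
Let $0<\alpha\le\frac29$, and let $\varphi,\psi\in C_c^\infty(\R)$ with $E[\psi]<0$. Then for all sufficiently large $x_0$, the solution with initial value $\varphi+\psi(\cdot-x_0)$ blows up in finite time. Consequently, the $C_c^\infty$ data that blow up in finite time are dense in $H^s(\R)$ for every $s<s_c$, and in particular in the energy space $H^{\frac\alpha2}(\R)$.
\end{corollary}

We now describe the proof. From here on we replace $u$ by $2u$, so that the equation reads
\begin{equation}\label{eq}
\partial_tu+\partial_x\big(u^2-D^\alpha u\big)=0,
\end{equation}
and negative energy means $\frac23\int u^3>\|D^{\frac\alpha2}u\|_{L^2}^2$. Put $a=D^\alpha u$ and $b=u^2$. The first moment of the energy density formally satisfies
\begin{equation}\label{formal1}
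\frac{d}{dt}\int x\Big(\frac23u^3-uD^\alpha u\Big)=\|b-a\|_{L^2}^2-\alpha\,(b-a,a).
\end{equation}
Comparing the centers of energy and of mass is an idea of Tao \cite{Tao} for the {\it defocusing} generalized KdV equation, see also Kim and Kwon \cite{KK}. In the present focusing problem, the right-hand side of \eqref{formal1} has no sign when $a$ is close to $b$. To control such nearly stationary states, we add the interaction functional of the conserved densities $u$ and $u^2$, which is familiar from scalar conservation laws \cite{Tartar,GP}:
\begin{equation}\label{formal2}
\frac{d}{dt}\iint_{y<x}u(y)\,u^2(x)\,dy\,dx=\frac13\|b\|_{L^2}^2+(a,b)-\int uJ[u].
\end{equation}
Here $J[u]$ is the nonlocal part of the mass flux, $\partial_xJ[u]=2u\,\partial_xD^\alpha u$. The key {\it new} ingredient is the estimate
\begin{equation}\label{formal3}
\int uJ[u]\le\frac23\|b\|_{L^2}^2+\sigma(\alpha)\|a\|_{L^2}^2,
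\end{equation}
with an explicit constant satisfying $\sigma(\alpha)<\frac23$ for $\alpha\le\frac29$. It follows that \eqref{formal1} plus $3\alpha$ times \eqref{formal2} is bounded below by $(1-\alpha)\|b-a\|_{L^2}^2+\alpha(2-3\sigma)\|a\|_{L^2}^2$, which is coercive. We prove a refined version of \eqref{formal3} by writing $\int uJ[u]$ exactly as an average of dyadic martingale quantities. (Representations of this kind for singular integrals go back to Petermichl \cite{Pet}.)

To reach a finite time conclusion, we replace the weight $x$ by Kato's weight $e^x$ \cite{Kato} and study the ratio of the weighted energy and mass, in the spirit of Levine's concavity method \cite{Levine}. The algebraic tail produced by $D^\alpha$ is incompatible with this weight. We therefore subtract first a small regular background that carries the whole tail. What remains decays faster than any exponential on the right.

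\begin{remark}\label{limits}
Theorem \ref{main} does not describe the singularity, and it does not cover the rest of the conjectured range, $\frac29<\alpha\le\frac12$. The number $\frac29$ comes from the requirement $\sigma(\alpha)<\frac23$. A formal computation indicates that the method cannot pass $\alpha=\frac14$. For that value, a multiple of $|x|^{-1/4}$ satisfies $a=b$ and $J[u]=\frac43u^3$, and all terms in \eqref{formal3} diverge logarithmically.
\end{remark}

The paper is organized as follows. In Section \ref{S2} we write $D^\alpha$ and its flux in terms of averages over intervals, and truncate the kernel. Section \ref{S3} contains the trilinear estimate and its weighted form. In Section \ref{S4} we decompose the solution and derive the virial-type identities. The Riccati inequality, Theorem \ref{main} and Corollary \ref{dense} are proved in Section \ref{S5}. The bound $\sigma(\alpha)<\frac23$ is checked in the Appendix.

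\smallskip
{\bf Notation.} All functions are real-valued. We write $(f,g)=\int fg$ and $\|f\|=\|f\|_{L^2}$, and for the weighted versions
$$
(f,g)_+=\int e^xfg\,dx,\qquad\|f\|_+^2=(f,f)_+,\qquad\tilde f=e^{x/2}f .
$$
The constants in $\lesssim$ and $O(\cdot)$ depend only on $\alpha$, unless a subscript indicates otherwise.

\section{Preliminaries on the operator $D^\alpha$}\label{S2}

Let $0<\alpha<1$. For $h>0$ define the averages
$$
A_hf(x)=\frac1h\int_x^{x+h}f,\qquad S_hf(x)=\frac1{2h}\int_{x-h}^{x+h}f .
$$
The symbol of $S_h$ is $\sin(h\xi)/(h\xi)$. Hence, for $0<s<2$,
\begin{equation}\label{Dav}
D^sf=\mu_s\int_0^\infty(f-S_hf)\,\frac{dh}{h^{1+s}},\qquad
\frac1{\mu_s}=\int_0^\infty\frac{h-\sin h}{h^{2+s}}\,dh=\frac{\pi}{2\,\Gamma(2+s)\sin\frac{\pi s}2}.
\end{equation}
We write $d\mu=\mu_\alpha h^{-1-\alpha}dh$. Interchanging the integrals in \eqref{Dav} gives the usual formula $D^\alpha f(x)=c_\alpha\int(f(x)-f(x+z))|z|^{-1-\alpha}dz$, with $c_\alpha=\mu_\alpha/(2+2\alpha)$.

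For $f\in H^1(\R)$ set
\begin{equation}\label{Jh}
J_h[f](x)=f(x)^2-\frac1h\int_{x-h}^xf(z)f(z+h)\,dz,\qquad J[f]=\int_0^\infty J_h[f]\,d\mu .
\end{equation}
Then $\|J_h[f]\|_{L^1}\lesssim\min\{h,1\}\|f\|_{H^1}^2$ and $\partial_xJ_h[f]=2f\,\partial_x(f-S_hf)$, so $J[f]$ is the flux that appears in \eqref{formal2}.

We now separate the short and long range parts of $D^\alpha$. Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. With $c_0=\int(1-\zeta)\,d\mu$, define
$$
Lf=c_0f+\int_0^1\zeta(h)(f-S_hf)\,d\mu,\qquad J_L[f]=c_0f^2+\int_0^1\zeta(h)J_h[f]\,d\mu .
$$
Then
\begin{equation}\label{split}
\partial_xJ_L[f]=2f\,\partial_xLf,\qquad D^\alpha f=Lf-g*f,\qquad g(z)=\int_{|z|}^\infty\frac{1-\zeta(h)}{2h}\,d\mu .
\end{equation}
The function $g$ is smooth, and it belongs to $L^1$ together with all its derivatives. Also,
$$
Lf(x)=c_0f(x)+\int\big(f(x)-f(x+z)\big)\ell(z)\,dz,\qquad\ell(z)=c_\alpha|z|^{-1-\alpha}-g(z),
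$$
where $\ell$ is even, nonnegative and supported in $[-1,1]$. Thus $L$ can be conjugated by an exponential.

\begin{lemma}\label{conj}
We have $e^{x/2}Le^{-x/2}=L_1+L_2$, where $L_1$ is symmetric, $L_2$ is antisymmetric, and both commute with $\partial_x$. The operators
$$
L_1-D^\alpha,\qquad L_2,\qquad\partial_xL_2+\tfrac\alpha2D^\alpha
$$
are bounded on $L^2$. Moreover, for $f\in H^1\cap C^1$ and $\beta\in W^{1,\infty}$,
\begin{equation}\label{comm}
|(\beta\,\partial_xf,L_1f)|\lesssim\|\partial_x\beta\|_{L^\infty}\|f\|_{H^{\alpha/2}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_1(z)=\cosh(\frac z2)\ell(z)$ and $\ell_2(z)=\sinh(\frac z2)\ell(z)$. The decomposition holds with
$$
L_1f(x)=c_1f(x)+\int\big(f(x)-f(x+z)\big)\ell_1(z)\,dz,\qquad L_2f(x)=\int f(x+z)\,\ell_2(z)\,dz,
$$
where $c_1=c_0+\int(\ell-\ell_1)$. Integration by parts gives $\partial_xL_2f=\int(f(x)-f(x+z))\,\ell_2'(z)\,dz$. The three boundedness statements follow, because
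$$
\ell_1-c_\alpha|z|^{-1-\alpha},\qquad\ell_2,\qquad\ell_2'+\tfrac\alpha2c_\alpha|z|^{-1-\alpha}
$$
are integrable. Next, by symmetrization,
$$
(\beta\,\partial_xf,L_1f)=-\frac{c_1}2\int f^2\partial_x\beta+\frac14\iint\ell_1(x-y)\big(\beta(x)\partial_x+\beta(y)\partial_y\big)\big(f(x)-f(y)\big)^2\,dx\,dy .
$$
Integrating by parts and using $|\ell_1(z)|+|z\ell_1'(z)|\lesssim|z|^{-1-\alpha}$, we obtain \eqref{comm}.
\end{proof}

\section{A trilinear estimate for the mass flux}\label{S3}

In this section $0<\alpha<1$. Given $f\in H^1(\R)$, we introduce its mean and its Haar coefficient on the interval $[x,x+2h]$,
$$
\mm(x,h)=\tfrac12\big(A_hf(x+h)+A_hf(x)\big)=A_{2h}f(x),\qquad\dd(x,h)=\tfrac12\big(A_hf(x+h)-A_hf(x)\big),
$$
and the positive measure on $\R\times(0,\infty)$
$$
d\nu=\frac1{\ln2}\,\dd(x,h)^2\,dx\,\frac{dh}h .
$$
All the quantities we need turn out to be moments of $\mm$ and $h^{-\alpha}$ with respect to $\nu$.

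\begin{lemma}\label{haar}
For $0<s<2$ let
\begin{equation}\label{gamma}
\gamma(s)=\frac{2(2^s-1)}{(2+s)\,\mu_s\ln2}=\frac{\pi\,(2^s-1)}{\ln2\;\Gamma(3+s)\sin\frac{\pi s}2}.
\end{equation}
Then the following relations hold:
\begin{gather}
\int d\nu=\int f^2,\qquad3\int\mm\,d\nu=\int f^3,\qquad6\int\mm^2\,d\nu\le\int f^4,\label{h1}\\
\int h^{-s}\,d\nu=\gamma(s)\,\|D^{\frac s2}f\|^2,\qquad\int fJ[f]=\frac{3+\alpha}{\gamma(\alpha)}\int\mm\,h^{-\alpha}\,d\nu .\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
For $j=2,3,4$ put $F_j(h)=\int(A_hf)^j\,dx$. This function is continuous on $(0,\infty)$, tends to $F_j(0)=\int f^j$ as $h\to0$, and tends to $0$ as $h\to\infty$. By translation invariance, $F_j(h)=\frac12\int[(\mm+\dd)^j+(\mm-\dd)^j]\,dx$, while $F_j(2h)=\int\mm^j\,dx$. Therefore
\begin{equation}\label{diffs}
F_j(h)-F_j(2h)=\begin{cases}\int\dd^2\,dx,&j=2,\\ \int3\,\mm\,\dd^2\,dx,&j=3,\\ \int(6\,\mm^2\dd^2+\dd^4)\,dx,&j=4.\end{cases}
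\end{equation}
Frullani's formula $\int_0^\infty(F_j(h)-F_j(2h))\frac{dh}h=F_j(0)\ln2$ now gives \eqref{h1}.

Let $\Delta_j(h)=F_j(0)-F_j(h)$. Since $F_j(h)-F_j(2h)=\Delta_j(2h)-\Delta_j(h)$, a change of variables and \eqref{diffs} yield
\begin{equation}\label{Deltas}
\int_0^\infty\frac{\Delta_2(h)}{h^{1+s}}\,dh=\frac{\ln2}{2^s-1}\int h^{-s}\,d\nu,\qquad
\int_0^\infty\frac{\Delta_3(h)}{h^{1+\alpha}}\,dh=\frac{3\ln2}{2^\alpha-1}\int\mm\,h^{-\alpha}\,d\nu .
\end{equation}
On the other hand, $h^jF_j(h)=\int(\int_{x-h}^xf)^j\,dx$. Differentiating in $h$ and setting $z=x-h$, we get
$$
(h^jF_j)'=j\int\Big(\int_z^{z+h}f\Big)^{j-1}f(z)\,dz .
$$
For $j=2$ the right-hand side equals $2h(f,S_hf)$. For $j=3$ one more differentiation gives $(h^3F_3)''=6h\int A_hf(z)\,f(z)f(z+h)\,dz$. In view of \eqref{Jh}, this means that
$$
(h^2\Delta_2)'=2h\,(f,f-S_hf),\qquad(h^3\Delta_3)''=6h\int fJ_h[f].
$$
We insert these formulas into \eqref{Dav} and \eqref{Jh} and integrate by parts in $h$. There are no boundary terms, because $(f,f-S_hf)=O_f(\min\{h^2,1\})$ and $\int fJ_h[f]=O_f(\min\{h,1\})$. The result is
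$$
\|D^{\frac s2}f\|^2=\frac{(2+s)\mu_s}2\int_0^\infty\frac{\Delta_2(h)}{h^{1+s}}\,dh,\qquad
\int fJ[f]=\frac{(2+\alpha)(3+\alpha)\mu_\alpha}6\int_0^\infty\frac{\Delta_3(h)}{h^{1+\alpha}}\,dh .
$$
Together with \eqref{Deltas}, this proves \eqref{h2}.
\end{proof}

We define
\begin{equation}\label{sigma}
\sigma=\sigma(\alpha)=\frac{(3+\alpha)^2}{16}\,\frac{\gamma(2\alpha)}{\gamma(\alpha)^2}.
\end{equation}

\begin{proposition}\label{trilinear}
For every $f\in H^1(\R)$ and $c\in\R$,
\begin{equation}\label{key}
\int fJ[f]\le\frac23\int f^4+\sigma\|D^\alpha f\|^2+4c^2\int f^2-\frac83\,c\int f^3+(3+\alpha)\,c\,(f,D^\alpha f).
\end{equation}
\end{proposition}

\begin{proof}
Expand the square in
$$
0\le4\int\Big(\mm-\frac{3+\alpha}{8\gamma(\alpha)}\,h^{-\alpha}-c\Big)^2d\nu,
$$
and evaluate the six terms by Lemma \ref{haar}, with $s=\alpha$ and $s=2\alpha$.
\end{proof}

The next lemma, proved in the Appendix, is the source of the restriction on $\alpha$.

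\begin{lemma}\label{numerics}
If $0<\alpha\le\frac29$, then $\sigma(\alpha)<\frac23$.
\end{lemma}

We need \eqref{key} with the weight $e^x$. For $q\ne0$ with $q,\tilde q\in H^1(\R)$, we use from now on the notation
\begin{equation}\label{notation}
\begin{gathered}
a=Lq,\qquad b=q^2,\qquad w=b-a,\\
Y=\|q\|_+^2,\qquad K=(q,a)_+,\qquad P=(q,b)_+,\qquad N=\tfrac23P-K,\\
H=\|a\|_+^2+\|b\|_+^2,\qquad\cR=(HY)^{\frac12}+Y .
\end{gathered}
\end{equation}
Thus $Y$ is a weighted mass, $-N$ is a weighted energy, $H$ is the quantity to be controlled, and $\cR$ is the size of the remainders. By the Cauchy-Schwarz inequality and Lemma \ref{conj},
\begin{equation}\label{basic}
|K|+\int e^x|q|^3+\|\tilde q\|\,\|\tilde q\|_{H^\alpha}\lesssim\cR,\qquad K=(\tilde q,L_1\tilde q)=\|D^{\frac\alpha2}\tilde q\|^2+O(Y).
\end{equation}

\begin{proposition}\label{weighted}
For every $\varepsilon>0$ there exists $C_\varepsilon$, independent of $q$, such that
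\begin{equation}\label{keyw}
(q,J_L[q])_+\le\frac23\|b\|_+^2+\sigma\|a\|_+^2-\frac1Y\Big(\frac23P-\frac{3+\alpha}4K\Big)^2+\varepsilon H+C_\varepsilon\cR .
\end{equation}
\end{proposition}

\begin{proof}
Take a nonzero $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$, and let $\kappa_j=\int e^{-z}\chi^j(z)\,dz$. Choosing $\chi$ close to the indicator function of $(0,1)$, we may assume that $|\kappa_j/\kappa_3-1|\le\varepsilon$ for $j=2,4$. Put $\chi_y=\chi(\cdot-y)$ and $f_y=\chi_yq$. We apply \eqref{key} to $f_y$, and average in $y$ by means of $\Av[F]=\kappa_3^{-1}\int e^yF(y)\,dy$. Since $\Av[\chi_y^j(x)]=\frac{\kappa_j}{\kappa_3}e^x$, we have
\begin{equation}\label{av1}
\Av\Big[\int f_y^j\Big]=\frac{\kappa_j}{\kappa_3}\int e^xq^j,\qquad j=2,3,4 .
\end{equation}
By \eqref{split}, $D^\alpha f_y=\chi_ya+r_y$ with $r_y=[L,\chi_y]q-g*f_y$. The function $|z|\ell(z)$ is integrable and supported in $[-1,1]$, so $\|r_y\|^2\lesssim_\varepsilon\int_{y-2}^{y+3}q^2$. Hence $\Av[\|r_y\|^2]\lesssim_\varepsilon Y$, and
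\begin{equation}\label{av2}
\Av\big[\|D^\alpha f_y\|^2\big]=\frac{\kappa_2}{\kappa_3}\|a\|_+^2+O_\varepsilon(\cR),\qquad
\Av\big[(f_y,D^\alpha f_y)\big]=\frac{\kappa_2}{\kappa_3}K+O_\varepsilon(Y).
\end{equation}

For the left-hand side of \eqref{key}, recall that
$$
\int fJ_h[f]=\int f^3-\frac1h\iint_{z<x<z+h}f(x)f(z)f(z+h)\,dx\,dz .
$$
In particular, H\"older's inequality gives $|\int f(J[f]-J_L[f])|\lesssim\int|f|^3$. If $z<x<z+h$ and $h\le1$, then
$$
\Av\big[\chi_y(x)\chi_y(z)\chi_y(z+h)\big]=e^x\big(1+O_\varepsilon(h)\big).
$$
It follows that $\Av[\int f_yJ_h[f_y]]=(q,J_h[q])_++O_\varepsilon(h\int e^x|q|^3)$ for $h\le1$. As $\int_0^1h\,d\mu<\infty$, we conclude that
\begin{equation}\label{av3}
\Av\Big[\int f_yJ[f_y]\Big]=(q,J_L[q])_++O_\varepsilon(\cR).
\end{equation}

Finally, we choose $c=\frac1{2Y}(\frac23P-\frac{3+\alpha}4K)$. Then $|c|\le(H/Y)^{1/2}$ and
$$
4c^2Y-\frac83cP+(3+\alpha)cK=-\frac1Y\Big(\frac23P-\frac{3+\alpha}4K\Big)^2 .
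$$
Since $c^2Y+|cK|\le2H$ and $|c|Y\le\cR$, the relations \eqref{av1}--\eqref{av3} give \eqref{keyw} with $C\varepsilon$ in place of $\varepsilon$.
\end{proof}

\section{Blow-up: Preliminaries}\label{S4}

From now on $0<\alpha\le\frac29$, and $u\in C([0,T^*);H^2)$ is a solution of \eqref{eq}.

\subsection{Decomposition of $u$}

By \eqref{split}, we have $\partial_tu+\partial_x(u^2-Lu)=-g'*u$. We write $u_0=q_0+\beta_0$, where $q_0,\beta_0\in H^2$, and let the background $\beta$ solve
\begin{equation}\label{beta}
\partial_t\beta+\partial_x(\beta^2-L\beta)=-g'*u,\qquad\beta(0)=\beta_0 .
\end{equation}
Then $q=u-\beta$ solves an equation which involves only the short range operator $L$:
\begin{equation}\label{q}
\partial_tq+\partial_x\big(q^2+2\beta q-Lq\big)=0,\qquad q(0)=q_0 .
\end{equation}
The source term in \eqref{beta} is controlled by the conserved mass of $u$, so $\beta$ remains regular even when $u$ is close to a singularity.

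\begin{lemma}[Control of the background]\label{background}
Given $\Theta\ge1$ and $\varepsilon_0>0$, there exists $\eta\in(0,1)$ with the following property. Suppose that $V\ge1/\eta$ and
\begin{equation}\label{small}
\|q_0\|+\|\beta_0\|\le\frac14,\qquad\Big(\|\partial_x\beta_0\|+\frac{\|u_0\|}V\Big)\Big(\|\partial_x^2\beta_0\|+\frac{\|u_0\|}V\Big)\le\eta V^2 .
\end{equation}
If $T<T^*$ and $T\le\Theta/V$, then \eqref{beta} has a solution $\beta\in C([0,T];H^2)$, and
\begin{equation}\label{apriori}
\|q(t)\|\le1,\qquad1+\|\beta(t)\|_{W^{1,\infty}}\le\varepsilon_0V\qquad\text{for }0\le t\le T .
\end{equation}
\end{lemma}

\begin{proof}
The source $g'*u$ is continuous in time with values in every $H^k$, with norm $O_k(\|u_0\|)$, and $\partial_xL$ is skew-adjoint. The energy method therefore gives a local solution $\beta$ in $H^2$, which can be continued as long as $\|\partial_x\beta\|_{L^\infty}$ stays bounded. It satisfies
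$$
\frac d{dt}\|\beta\|\lesssim\|u_0\|,\qquad\frac d{dt}\|\partial_x^j\beta\|\lesssim\|\partial_x\beta\|_{L^\infty}\|\partial_x^j\beta\|+\|u_0\|,\quad j=1,2 .
$$
As long as $t\le T$ and $\|\partial_x\beta\|_{L^\infty}\le V$, Gronwall's inequality gives $\|\partial_x^j\beta(t)\|\lesssim_\Theta\|\partial_x^j\beta_0\|+\|u_0\|/V$ for $j=1,2$. Hence
$$
\|\partial_x\beta\|_{L^\infty}^2\le\|\partial_x\beta\|\,\|\partial_x^2\beta\|\lesssim_\Theta\eta V^2 .
$$
For small $\eta$, a continuity argument extends this bound to all of $[0,T]$. In addition, $\|\beta(t)\|\le\frac14+C\Theta/V\le\frac12$, so that $\|q(t)\|\le\frac34$. Since $\|\beta\|_{L^\infty}\lesssim\|\beta\|+\|\partial_x\beta\|_{L^\infty}$, we obtain \eqref{apriori} by decreasing $\eta$.
\end{proof}

Multiplying \eqref{q} by $2q$ and using \eqref{split}, we find the local mass balance
\begin{equation}\label{localmass}
\partial_t(q^2)+\partial_x\Big(\frac43q^3+2\beta q^2-J_L[q]\Big)=-2q^2\,\partial_x\beta .
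\end{equation}

\begin{lemma}[Exponential decay]\label{expdecay}
Let $q,\beta\in C([0,T];H^2)$ satisfy \eqref{q}. Assume that $q_0\ne0$ and that $q_0(x)=0$ for large positive $x$. Then $q(t)\neq0$ for all $t$, and for all $\kappa\ge0$ and $s<2$,
$$
e^{\kappa x}q\in C([0,T];H^s)\cap C^1([0,T];H^{s-1-\alpha}).
$$
\end{lemma}

\begin{proof}
The first claim follows by integrating \eqref{localmass} in $x$ and applying Gronwall's inequality. Let $\kappa>0$ and $\phi_n=e^{\kappa x}/(1+e^{\kappa x}/n)$, so that $0<\phi_n'\le\kappa\phi_n$ and $|\phi_n''|\le\kappa\phi_n'$. For $h\le1$, the inequality $2q(z)q(z+h)\le q(z)^2+q(z+h)^2$ gives
$$
\int\phi_n'J_h[q]=\int\phi_n'q^2-\int A_h\phi_n'(z)\,q(z)q(z+h)\,dz\ge\int(\phi_n'-S_h\phi_n')\,q^2\ge-C_\kappa h\int\phi_nq^2 .
$$
By \eqref{localmass}, we get $\frac d{dt}\int\phi_nq^2\le C\int\phi_nq^2$, where $C$ depends on $\kappa$, $q$ and $\beta$, but not on $n$. Letting $n\to\infty$, we see that $e^{\kappa x}q\in L^\infty(0,T;L^2)$ for every $\kappa\geq0$.

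Interpolation on unit intervals, followed by H\"older's inequality, gives
$$
\|e^{\theta\kappa x}f\|_{H^{2(1-\theta)}}\lesssim_{\kappa,\theta}\|e^{\kappa x}f\|^\theta\,\|f\|_{H^2}^{1-\theta},\qquad0<\theta<1 .
$$
Taking $f=q(t)-q(t')$ yields the continuity in $H^s$. The regularity of $\partial_tq$ then follows from \eqref{q}.
\end{proof}

\subsection{Virial-type estimates}

In addition to the quantities in \eqref{notation}, we introduce the weighted interaction functional
\begin{equation}\label{G}
G=\int\Psi\,q^2\,dx,\qquad\Psi(x)=\int_{-\infty}^xe^yq(y)\,dy .
\end{equation}
By the Cauchy-Schwarz inequality, $|\Psi|\le e^x\|q\|$. Therefore
\begin{equation}\label{Gbound}
|G|\le\|q\|\,Y .
\end{equation}

\begin{lemma}\label{virial}
Under the assumptions of Lemma \ref{expdecay}, suppose that $\|q(t)\|\le1$ and $1+\|\beta(t)\|_{W^{1,\infty}}\le B$ on $[0,T]$. Then $Y$, $N$ and $G$ are $C^1$ functions of $t$, and
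\begin{align}
\frac{dY}{dt}&=\frac43P-(1+\alpha)K+O(BY),\label{dY}\\
\frac{dN}{dt}&=\|w\|_+^2-\alpha\,(w,a)_++O(B\cR),\label{dN}\\
\frac{dG}{dt}&=\frac13\|b\|_+^2+(a,b)_+-(q,J_L[q])_++O(B\cR).\label{dG}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{expdecay} with $s=\frac74$ justifies all the computations below. By \eqref{q} and Lemma \ref{conj},
$$
\partial_t\tilde q=-\big(\partial_x-\tfrac12\big)\big(\tilde w+2\beta\tilde q\big),\qquad\tilde w=\tilde b-\tilde a,\qquad\tilde a=(L_1+L_2)\tilde q .
$$

{\it The mass.} In $\frac{dY}{dt}=2(\tilde q,\partial_t\tilde q)$, the terms containing $b$ and $\beta$ contribute $\frac43P+2\int e^x(\beta-\partial_x\beta)q^2$. Since $\partial_xL_1$ and $L_2$ are antisymmetric, the term containing $a$ contributes
$$
2\big(\tilde q,(\partial_x-\tfrac12)(L_1+L_2)\tilde q\big)=2(\tilde q,\partial_xL_2\tilde q)-(\tilde q,L_1\tilde q)=-(1+\alpha)K+O(Y).
$$
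This proves \eqref{dY}.

{\it The energy.} As $K=(\tilde q,L_1\tilde q)$, we have $\frac{dN}{dt}=2(\partial_t\tilde q,\tilde b-L_1\tilde q)$, and $\tilde b-L_1\tilde q=\tilde w+L_2\tilde q$. By Lemma \ref{conj}, the part without $\beta$ equals
$$
-2\big((\partial_x-\tfrac12)\tilde w,\,\tilde w+L_2\tilde q\big)=\|\tilde w\|^2+2\big(\tilde w,(\partial_x+\tfrac12)L_2\tilde q\big)=\|w\|_+^2-\alpha(w,a)_++O(\cR).
$$
The part containing $\beta$ is
$$
-\frac43\int e^x(2\partial_x\beta-\beta)\,q^3+4(\beta\,\partial_x\tilde q,L_1\tilde q)+4\big((\partial_x\beta-\tfrac12\beta)\tilde q,L_1\tilde q\big).
$$
It is $O(B\cR)$ by \eqref{comm} and \eqref{basic}, which proves \eqref{dN}.

{\it The interaction functional.} We have $\partial_x\Psi=e^xq$ and
$$
\partial_t\Psi=-e^x(w+2\beta q)+\Omega,\qquad\Omega(x)=\int_{-\infty}^xe^y(w+2\beta q)\,dy .
$$
Combining this with \eqref{localmass}, we obtain
$$
\frac{dG}{dt}=\int e^x\Big(\frac43q^4-qJ_L[q]-q^2w\Big)+\int\Omega\,q^2-2\int\Psi\,q^2\,\partial_x\beta .
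$$
The first integral is the main term in \eqref{dG}, and the last one is $O(BY)$. Finally, $|\Omega(x)|\le e^{x/2}\|w+2\beta q\|_+$ and $\int e^{x/2}q^2\le\|q\|\,Y^{1/2}$, so the middle integral is $O(B\cR)$.
\end{proof}

\section{Finite time blow-up}\label{S5}

We consider the ratio
$$
v(t)=\frac{N(t)+3\alpha\,G(t)}{Y(t)} .
$$

\begin{proposition}[Riccati inequality]\label{riccati}
There exist $\delta,\varepsilon_0\in(0,1)$, depending only on $\alpha$, such that, in the setting of Lemma \ref{virial},
$$
\frac{dv}{dt}\ge\delta\,v^2\qquad\text{at every time when }\ v\ge B/\varepsilon_0 .
$$
\end{proposition}

\begin{proof}
Assume that $v\ge B/\varepsilon_0\ge1/\varepsilon_0$. By \eqref{Gbound} we have $|N-vY|\le Y$, and by \eqref{basic} we have $K\ge-CY$. Hence $\frac23P>K$ and $\frac23P\ge(v-1-C)Y$. If $\varepsilon_0$ is small, it follows that
\begin{equation}\label{regime}
P\ge vY,\qquad|K|\le\frac23P,\qquad H\ge\frac{P^2}Y\ge v^2Y,\qquad\cR\le\frac{2H}v .
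\end{equation}
Set $p=P/Y^{1/2}$ and $k=K/Y^{1/2}$. Using \eqref{dY} and $vY\le P\le\cR$, we find
\begin{equation}\label{r1}
v\,\frac{dY}{dt}=\Big(\frac23p-k\Big)\Big(\frac43p-(1+\alpha)k\Big)+O(B\cR).
\end{equation}
Next, since $w=b-a$, we have the algebraic identity
\begin{multline*}
\|w\|_+^2-\alpha(w,a)_++3\alpha\Big(\frac13\|b\|_+^2+(a,b)_+-\frac23\|b\|_+^2-\sigma\|a\|_+^2\Big)\\
=(1-\alpha)\|w\|_+^2+\alpha(2-3\sigma)\|a\|_+^2 .
\end{multline*}
Therefore \eqref{dN}, \eqref{dG} and Proposition \ref{weighted} give, for any $\varepsilon>0$,
\begin{multline}\label{r2}
\frac d{dt}(N+3\alpha G)\ge(1-\alpha)\|w\|_+^2+\alpha(2-3\sigma)\|a\|_+^2\\
+3\alpha\Big(\frac23p-\frac{3+\alpha}4k\Big)^2-\varepsilon H-C_\varepsilon B\cR .
\end{multline}
Subtracting \eqref{r1} from \eqref{r2}, we obtain
\begin{equation}\label{r3}
Y\,\frac{dv}{dt}\ge(1-\alpha)\big(\|w\|_+^2-(p-k)^2\big)+\alpha(2-3\sigma)\|a\|_+^2+\mathcal F-\varepsilon H-C_\varepsilon B\cR,
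\end{equation}
where
\begin{align*}
\mathcal F&=(1-\alpha)(p-k)^2+3\alpha\Big(\frac23p-\frac{3+\alpha}4k\Big)^2-\Big(\frac23p-k\Big)\Big(\frac43p-(1+\alpha)k\Big)\\
&=\frac{1+3\alpha}9\,p^2-\frac{\alpha(1+3\alpha)}3\,pk-\alpha\Big(2-\frac{3(3+\alpha)^2}{16}\Big)k^2 .
\end{align*}
The coefficient of $k^2$ is at least $-\frac{5\alpha}{16}$, and $|k|\le\frac23p$. Thus, for $0<\alpha\le\frac29$,
$$
\mathcal F\ge\Big(\frac{(1+3\alpha)(1-2\alpha)}9-\frac{5\alpha}{36}\Big)p^2\ge\frac{35}{486}\,p^2\ge\frac1{40}(p-k)^2 .
$$
Moreover, $(p-k)^2=(q,w)_+^2/Y\le\|w\|_+^2$. Consequently, the sum of the first three terms on the right of \eqref{r3} is at least
$$
\frac1{40}\|w\|_+^2+\alpha(2-3\sigma)\|a\|_+^2\ge3\delta H
$$
for some $\delta=\delta(\alpha)\in(0,1)$. Here we used Lemma \ref{numerics} and $b=w+a$.

We now take $\varepsilon=\delta$. By \eqref{regime} we have $B\cR\le2\varepsilon_0H$, and we decrease $\varepsilon_0$ so that $2C_\varepsilon\varepsilon_0\le\delta$. Then $Y\frac{dv}{dt}\ge\delta H\ge\delta v^2Y$.
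\end{proof}

Let $\eta$ be given by Lemma \ref{background} for this $\varepsilon_0$ and for $\Theta=1/\delta$. We arrive at the following criterion.

\begin{proposition}\label{criterion}
Let $u_0=q_0+\beta_0$, where $q_0,\beta_0\in H^2(\R)$, $q_0\ne0$, and $q_0(x)=0$ for large positive $x$. Suppose that for some $V\ge1/\eta$ the conditions \eqref{small} hold and
\begin{equation}\label{negative}
N[q_0]\ge2V\,Y[q_0].
\end{equation}
Then the solution of \eqref{eq} with initial value $u_0$ satisfies $T^*\le1/(\delta V)$.
\end{proposition}

\begin{proof}
Suppose that $T^*>T:=1/(\delta V)$. By Lemmas \ref{background} and \ref{expdecay}, the hypotheses of Lemma \ref{virial} hold on $[0,T]$ with $B=\varepsilon_0V$, and $Y>0$. Hence $v\in C^1([0,T])$. By \eqref{negative} and \eqref{Gbound}, $v(0)\ge2V-1>V$. Proposition \ref{riccati} then shows that $v>V$ and $\frac{dv}{dt}\ge\delta v^2$ throughout $[0,T]$. This gives
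$$
0<\frac1{v(T)}\le\frac1{v(0)}-\delta T<0,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{InstLabel}]\let\relax\relax
\end{proof}
\end{document}
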